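\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fr}{\mathfrak r}
\newcommand{\oG}{\overline G}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\p}{\partial}
\newcommand{\no}[1]{{:}\,#1\,{:}}
\newcommand{\rsum}{\sideset{}{^{\mathrm{reg}}}\sum}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cl}{cl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

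\title{Classification of Quantum Integrable Hierarchies\\ by Scattering Phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify all formal deformations of $N$ copies of the quantum Hopf hierarchy by commuting local Hamiltonians. They include the quantum KdV and ILW hierarchies. Up to quantum Miura transformations, the deformations correspond bijectively to skew-symmetric two-body scattering phases, and each of them is solved by the Bethe equations with its phase. For $N=1$, one additional conservation law implies integrability. The deformations satisfying the string equation are exactly the quantum double ramification hierarchies of semisimple cohomological field theories. As an application, we quantize every semisimple Hamiltonian hierarchy of hydrodynamic type.
\end{abstract}

\section{Introduction}

The intermediate long wave (ILW) equation is one of the simplest integrable deformations of the Hopf equation $u_t=uu_x$. Its higher flows come from a single Lax operator~\cite{BR18}. They also form the double ramification (DR) hierarchy of the Hodge class~\cite{Bur15}, and this second description provides a quantization~\cite{BR16}. After a rescaling of the field, the quantum Hamiltonian is
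\begin{gather}\label{eq:ILW}
\oG_1^{\mathrm{ILW}}=\frac16\sum_{a+b+c=0}\no{p_ap_bp_c}-\frac{p_0}{24}+(\sigma+\mu)\sum_{g,n\ge1}s^{2g-1}(\sigma\mu)^{g-1}\frac{|B_{2g}|}{(2g)!}n^{2g}p_{-n}p_n+\mathrm{const},
\end{gather}
where $[p_a,p_b]=a\delta_{a+b,0}$, $s^2={\rm i}\hbar$ and $\sigma=-\eps^2/({\rm i}\hbar)$. For $\mu=0$ this is the quantum KdV Hamiltonian. The same construction attaches commuting local operators to any cohomological field theory (CohFT).

For $s=0$ one gets Eliashberg's quantum Hopf hierarchy~\cite{Eli07}, which is a system of free fermions~\cite{Ros08,Dub16}. The spectrum of its KdV deformation was studied in~\cite{RY21,IR22} and found to first order in~\cite{IR24}. For the relation with the quantum Benjamin--Ono hierarchy see~\cite{BH26}.

It is natural to ask which other integrable deformations exist, and what distinguishes those that come from moduli spaces of curves. For classical scalar equations, an answer to the second question is proposed by the Hodge universality conjecture~\cite{DLYZ16,BR25}, proved for nonzero dispersion in~\cite{HI26}. In the quantum case, computations at low order in~\cite{BDGR20} suggested that all scalar hierarchies obeying the DR recursion come from CohFTs. We are not aware of a quantum classification valid to all orders.

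Here we answer both questions in the quantum case, for any number of fields. To each skew-symmetric kernel $\theta_{\alpha\beta}(y,y')$ we attach a hierarchy of commuting local Hamiltonians, whose spectrum is given by the regularized Bethe equations
\begin{gather*}
y^\alpha_i-\sum_{\beta,j}\theta_{\alpha\beta}\big(y^\alpha_i,y^\beta_j\big)=m_\alpha+\lambda^\alpha_i-i+\tfrac12 .
\end{gather*}
We prove that \emph{every} local commuting deformation of the Hopf hierarchy is equivalent to exactly one of these. No recursion, tau-structure or Lax operator is assumed, and for one field two commuting operators are enough. We then show that the string equation alone characterizes the DR hierarchies. This is a quantum form of Hodge universality in every rank. The classification also yields a quantization of semisimple Hamiltonian hierarchies of hydrodynamic type, whether or not they come from a Frobenius manifold, and it implies a conjecture of van Ittersum and Ruzza~\cite{IR22}. All statements concern formal series in $s$ at fixed $\sigma$, so they do not specialize to a classification of classical dispersive equations.

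That integrable theories should be parametrized by scattering phases is a familiar expectation in physics~\cite{SZ17,DDY22}, and several of our tools originate there. Our deformation equation is a vertex algebra version of the bilocal and generalized $T\overline T$ deformations of~\cite{BBL09,SZ17}, and our twist is the boost deformation of~\cite{BBL09}. The factorization of mean values is due to Zamolodchikov~\cite{Zam04}, and the resulting Burgers equation appears in~\cite{CNST16,SZ17}. Mean currents in Bethe ansatz models were computed in~\cite{BPP20}. The role of a second conservation law was explained in scattering theory by Parke~\cite{Par80}. Our analysis of resonances is in the spirit of Zakharov and Schulman~\cite{ZS88}, and quartic fermionic operators were applied to quantum KdV in~\cite{IR24}.

\section{Quantum hierarchies}\label{section:hierarchies}

Let $\big[p^\alpha_a,p^\beta_b\big]=a\delta^{\alpha\beta}\delta_{a+b,0}$, where $1\le\alpha,\beta\le N$ and $a,b\in\Z$. For $m\in\C^N$ these operators act on the Fock space $\cF_m=\C[p^\alpha_{-1},p^\alpha_{-2},\dots]$, with $p^\alpha_0=m_\alpha$. Setting $\deg p^\alpha_{-a}=a$, we split $\cF_m$ into finite-dimensional pieces $\cF_{m,n}$, $n\ge0$. To avoid factors of ${\rm i}$ we use an imaginary coordinate on the circle:
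\begin{gather*}
u^\alpha(x)=\sum_{n\in\Z}p^\alpha_n{\rm e}^{-nx},\qquad \p=\p_x .
\end{gather*}
A \emph{local field} $A(x)=\sum A_n{\rm e}^{-nx}$ is a normally ordered polynomial in the $u^\alpha$ and their derivatives. Its zero mode $\int A:=A_0$ is a \emph{local functional}. We denote the space of local fields by $\cV$ and the Lie algebra of local functionals, constants included, by $\fg$.

For a partition $\lambda$, define the shifted symmetric functions $Q_j(\lambda)$ by
\begin{gather*}
\sum_{j\ge0}Q_j(\lambda)z^{j-1}=\sum_{i\ge1}{\rm e}^{z(\lambda_i-i+1/2)},
\end{gather*}
so that $Q_0=1$ and $Q_1=0$. Products of Schur functions form a basis $|\lambda\rangle$ of $\cF_m$, indexed by $N$-tuples of partitions $\lambda=\big(\lambda^1,\dots,\lambda^N\big)$. Let $W:=\C[y]^N$, and let $e_\alpha$ be the standard basis of $\C^N$. Products, derivatives, integrals and compositions in $W$ are taken componentwise. For each $\Phi\in W$ there is a local functional $I(\Phi)$ with
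\begin{gather}\label{eq:Hopf}
I(\Phi)|\lambda\rangle=\sum_{\alpha=1}^N\sum_{j\ge0}Q_j(\lambda^\alpha)\Phi_\alpha^{(j)}(m_\alpha)\,|\lambda\rangle ,
\end{gather}
see~\cite{Dub16} or formula~\eqref{eq:bosonization} below. The abelian subalgebra $\fh:=I(W)\subset\fg$ is the \emph{quantum Hopf hierarchy}. Its joint spectrum on $\cF_m$ is simple. It is spanned by $1$ and the functionals $I_f:=I\big(\int_0^yf\big)$, $f\in W$.

Suppose that pairwise commuting elements
\begin{gather*}
H(f)=I_f+O(s)\in\fg[[s]],\qquad f\in W,
\end{gather*}
depend linearly on $f$. We extend $H$ to $W[[s]]$ and call
\begin{gather*}
\cH:=\C[[s]]\oplus H(W[[s]])
\end{gather*}
a \emph{quantum hierarchy}. The lowest nonzero coefficient of any element of $\cH$ lies in $\fh$. Two hierarchies are \emph{equivalent} if one is mapped onto the other by a \emph{quantum Miura transformation} ${\rm e}^{\ad K}$, $K\in s\fg[[s]]$.

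Let us recall the geometric examples. Equip $\C^N$ with the standard bilinear form and fix a vector $\one=\sum\nu_\alpha e_\alpha$ with all $\nu_\alpha\ne0$. Let $\fr$ be the space of polynomial $N\times N$ matrices $r(z)=\sum_{\ell\ge0}r_\ell z^\ell$ with $r(z)+r(-z)^T=0$. Given $r\in s\fr[[s]]$, put $e'_\alpha={\rm e}^{r_0}e_\alpha$ and consider the topological field theory
\begin{gather*}
(v_1,\dots,v_n)\mapsto\sum_\alpha(\one,e'_\alpha)^{2-2g-n}\prod_{i=1}^n(v_i,e'_\alpha).
\end{gather*}
The Givental action of $R={\rm e}^{r-r_0}$, in the conventions of~\cite[Section~2]{PPZ15}, turns it into a CohFT $c^r$ with unit $\one$. Its quantum DR Hamiltonians are $\oG_{v,-1}=(v,p_0)$ and
\begin{gather}\label{eq:DR}
\oG_{v,d}=\sum_{2g-1+n>0}\frac1{n!}\sum_{a_1+\dots+a_n=0}\int_{\oM_{g,n+1}}\DR_g(0,a_1,\dots,a_n)\,\psi_1^d\;\no{c^r_{g,n+1}(v,p_{a_1},\dots,p_{a_n})},
\end{gather}
where $d\ge0$, $v\in\C^N$ and $p_a=\sum p_a^\alpha e_\alpha$. The part of $c^r$ of complex degree $\ell$ contributes only if
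\begin{gather}\label{eq:dimension}
2g+n=d+\ell+2.
\end{gather}
The cycle $\DR_g$ is a polynomial of degree at most $2g$ in the $a_i$, by a theorem of Pixton and Zagier (see~\cite{Spe24}), so $\oG_{v,d}\in\fg[[s]]$. By~\cite{BR16}, these functionals commute, $\oG_{e_\alpha,d}$ reduces at $s=0$ to $\nu_\alpha^{-d-1}I\big(y^{d+2}e_\alpha\big)/(d+2)!$, and the \emph{string equation} holds:
\begin{gather*}
\p_\one\oG_{v,d}=\oG_{v,d-1},\qquad \p_\one:=\sum_\alpha\nu_\alpha\frac{\p}{\p u^\alpha}.
\end{gather*}
Hence they generate a quantum hierarchy $\cH^\DR(r)$ that is preserved by $\p_\one$.

By Teleman's theorem~\cite{Tel12}, every semisimple CohFT becomes some $c^r$ once its part of degree~$\ell$ is multiplied by $s^\ell$. The parameters $\hbar$ and $\eps$ of~\cite{BR16} are recovered by multiplying the CohFT by the Hodge class $\sum\sigma^jc_j(\mathbb E)$ before this rescaling, and then passing to $s^{d+2}\oG_{v,d}(u/s)$. So~\eqref{eq:DR} covers all semisimple quantum DR hierarchies, and in particular~\eqref{eq:ILW}.

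\section{Classification of quantum hierarchies}

Sections~\ref{subsection:fields} and~\ref{subsection:currents} collect the algebraic tools and solve the problem to first order. The main result is Theorem~\ref{main theorem} in Section~\ref{subsection:classification}. Its consequences are derived in Section~\ref{subsection:consequences}.

\subsection{Local fields and their symbols}\label{subsection:fields}

The operator product expansion
\begin{gather}\label{eq:OPE}
A(x+z)B(x)=\sum_{k\in\Z}(A_{(k)}B)(x)z^{-k-1}
\end{gather}
makes $\cV$ a vertex algebra with translation operator $\p$. It is the Heisenberg vertex algebra in the cylindrical coordinate~\cite[Section~4.2]{Zhu96}. We refer to~\cite{Kac98} for the general facts used below. One has
\begin{gather}\label{eq:commutator}
[A_n,B(x)]={\rm e}^{nx}\sum_{k\ge0}\frac{n^k}{k!}(A_{(k)}B)(x),
\end{gather}
and in particular $A_{(0)}=\ad\int A$. In any vertex algebra, $\p$ and $A_{(0)}$ are commuting derivations of all the products, and $(\p A)_{(0)}=0$. Define
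\begin{gather*}
A\circ B:=\frac12\big(A_{(-1)}B+B_{(-1)}A\big),\qquad S(A,B):=\sum_{k\ge1}\frac{(-\p)^{k-1}}{k!}A_{(k)}B .
\end{gather*}
The skew-symmetry axiom and the rule $A_{(k)}\p B=\p(A_{(k)}B)+kA_{(k-1)}B$ give, again in any vertex algebra,
\begin{gather}\label{eq:S}
S(A,B)=S(B,A),\qquad \p S(A,B)=A_{(0)}B+B_{(0)}A,\qquad S(A,\p B)=A_{(0)}B .
\end{gather}

By the boson--fermion correspondence, $\bigoplus_{m\in\Z^N}\cF_m$ is the Fock space of fermions $\psi_k$, $\psi_k^*$, where $k$ is a half-integer carrying a colour $\alpha\in\{1,\dots,N\}$. The occupied sites of colour $\alpha$ in $|\lambda\rangle$ are $m_\alpha+\lambda_i^\alpha-i+\frac12$. The local fields are precisely the fields that are neutral in each colour, that is, the expressions
\begin{gather*}
A(x)=\sum_{n\ge0}\frac1{n!^2}\sum_{k,l}\varphi_n(k,l)\,{\rm e}^{x\sum(k_i-l_i)}\,\no{\psi_{k_1}\psi^*_{l_1}\cdots\psi_{k_n}\psi^*_{l_n}}
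\end{gather*}
with finitely many nonzero $\varphi_n$. Here $\varphi_n$ is skew-symmetric in the $k_i$ and in the $l_i$, is a polynomial for each choice of colours, and vanishes unless each colour occurs equally often in $k$ and in $l$. The \emph{symbols} $\varphi_n$ are uniquely determined by $A$. The symbols of $\int A$ are their restrictions to the hyperplanes $\sum k_i=\sum l_i$. Since $\p$ multiplies $\varphi_n$ by $\sum(k_i-l_i)$, we have $\ker\p=\C$ and $\ker\int=\p\cV$.

For each colour, the fields $\psi(x)=\sum\psi_k{\rm e}^{kx}$ and $\psi^*(x)=\sum\psi^*_k{\rm e}^{-kx}$ satisfy
\begin{gather}\label{eq:bosonization}
\psi\big(x+\tfrac z2\big)\psi^*\big(x-\tfrac z2\big)=\frac1{2\sinh\frac z2}+\sum_{k,l}{\rm e}^{z\frac{k+l}2}{\rm e}^{(k-l)x}\no{\psi_k\psi_l^*}=\frac{\no{\exp\int_{x-z/2}^{x+z/2}u}}{2\sinh\frac z2}.
\end{gather}
The zero mode of the coefficient of $z^d$ is $I_f$ for $f=y^de_\alpha/d!$. Thus $I_f=\sum f(k)\no{\psi_k\psi_k^*}+\mathrm{const}$, where $f(k)$ means $f_\alpha(k)$ for $k$ of colour $\alpha$. It follows that $\fh$ consists of the functionals with $\varphi_n=0$ for $n\ge2$, and that $\ad I_f$ multiplies $\varphi_n$ by
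\begin{gather*}
\Delta_f:=\sum_{i=1}^n\big(f(k_i)-f(l_i)\big).
\end{gather*}
For $f=\big(y^2,\dots,y^2\big)$ and $n\ge2$, the function $\Delta_f$ is not identically zero on the hyperplane. For this $f$ and any $K\in\fg$ we conclude that
\begin{gather}\label{eq:normalizer}
[I_f,K]\in\fh\quad\Longrightarrow\quad K\in\fh .
\end{gather}

The algebra $\cV$ is graded by conformal \emph{weight}. The fields $\psi$, $\psi^*$ have weight $\frac12$, the fields $u^\alpha$ have weight $1$, the operator $\p$ raises the weight by $1$, and the product $A_{(k)}B$ lowers the total weight by $k+1$. A normally ordered monomial differs from the corresponding iterated $(-1)$-product by contractions, which have lower weight. So a field of weight at most $w$ has $\deg\varphi_n\le w-n$. The coefficient of $z^d$ in~\eqref{eq:bosonization} has weight $d+1$.

We call a field \emph{bilinear} if $\varphi_n=0$ for $n\ge2$, and then refer to $\varphi_1$ as its symbol.

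\begin{lemma}\label{lemma:bilinear}
If $A$ and $B$ are bilinear with symbols $a(k,l)$ and $b(k,l)$, then $\int A_{(1)}B=I\big(a(y,y)b(y,y)\big)$.
\end{lemma}
\begin{proof}
Put $\gamma_n(k)=a(k,k+n)b(k+n,k)$, and let $\Gamma_n$ be a primitive of $\gamma_n$. Then
\begin{gather*}
[A_n,B_{-n}]=\sum_k\gamma_n(k)\big(\psi_k\psi_k^*-\psi_{k+n}\psi^*_{k+n}\big)=I\big(\Gamma_n(y)-\Gamma_n(y-n)\big).
\end{gather*}
The second equality follows from~\eqref{eq:Hopf}, because shifting the occupied sites by $-n$ replaces $m_\alpha$ by $m_\alpha-n$. Take the coefficient of $n$ and use~\eqref{eq:commutator}.
\end{proof}

\subsection{Currents and infinitesimal deformations}\label{subsection:currents}

Let $Z\in W[[s]]$ have components $Z_\alpha=y+O(s)$, and let $X$ be its compositional inverse. For $f,h\in W$ write $\widetilde f(y)=f(X(y))$ and
\begin{gather}\label{eq:Phi Psi}
\Phi_f:=\int_0^{X(y)}f\,{\rm d}Z+\frac12f(0)Z(0),\qquad \Psi_{f,h}:=\int_0^{X(y)}f\,{\rm d}h+\frac12f(0)h(0).
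\end{gather}
Then $\Phi_f'=\widetilde f$, $\Psi_{f,h}'=\widetilde f\,\widetilde h'$ and $\Psi_{f,h}+\Psi_{h,f}=\widetilde f\,\widetilde h$. The \emph{free currents} associated with $Z$ are the bilinear fields $\rho_f$ and $j_{f,h}$ with symbols
\begin{gather*}
\widetilde f\left(\frac{k+l}2\right)\qquad\text{and}\qquad\widetilde f\left(\frac{k+l}2\right)\frac{\widetilde h(k)-\widetilde h(l)}{k-l},
\end{gather*}
whose constant terms are fixed by $\int\rho_f=I(\Phi_f)$ and $\int j_{f,h}=I(\Psi_{f,h})$. With the notation $\p_h:=(\rho_h)_{(0)}$, they satisfy
\begin{gather}\label{eq:continuity}
\p_h\rho_f=\p j_{f,h},\qquad \int(j_{f,h}+j_{h,f})=\int S(\rho_f,\rho_h).
\end{gather}
The first identity is clear from the symbols, and the second follows from Lemma~\ref{lemma:bilinear}.

We view elements of $\Lambda^2W$ as polynomial kernels with $\vartheta_{\alpha\beta}(y,y')=-\vartheta_{\beta\alpha}(y',y)$. Let $\{f_a\}$ be the monomial basis of $W$. We abbreviate $\rho_{f_a}$ to $\rho_a$, and so on, and sum over repeated indices $a$, $b$. For $\vartheta=\vartheta^{ab}f_a\otimes f_b\in\Lambda^2W$ put
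\begin{gather*}
Y_\vartheta(f):=\vartheta^{ab}\int j_{a,f}\circ\rho_b ,
\end{gather*}
using the free currents with $Z=y$.

\begin{lemma}\label{lemma:cocycles}
Let $U=W$, or let $N=1$ and $U$ be the span of $y^2$ and a polynomial of degree at least $3$. Suppose that a linear map $Y\colon U\to\fg$ satisfies $[I_f,Y(h)]=[I_h,Y(f)]$. Then there are $\vartheta\in\Lambda^2W$ and $K\in\fg$ such that
\begin{gather}\label{eq:decomposition}
Y(f)\equiv Y_\vartheta(f)+[I_f,K]\pmod\fh,\qquad f\in U.
\end{gather}
The kernel $\res Y:=\vartheta$ is unique, and the symbol $\varphi_2$ of $Y(f)$ satisfies
\begin{gather}\label{eq:residue}
\varphi_2(k,k)=\big(f'(k_1)-f'(k_2)\big)\vartheta(k_1,k_2).
\end{gather}
\end{lemma}
\begin{proof}
Fix $n\ge2$ and the colours. The hypothesis says that the symbol $\varphi_n$ of $Y(f)$ equals $\Delta_f\chi_n$ for a rational function $\chi_n$ on the hyperplane $\sum k_i=\sum l_i$, independent of $f$. Taking $f=\big(y^2,\dots,y^2\big)$, we see that only finitely many $\chi_n$ are nonzero.

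Let $n\ge3$. If $U=W$, the functions $\Delta_f$ vanish simultaneously only where $l$ is a permutation of $k$. This locus has codimension $n-1\ge2$ in the hyperplane, so $\chi_n$ is a polynomial. In the second case, $\Delta_{y^2}$ is a quadratic form of rank $2n-2\ge4$ on the hyperplane, hence irreducible. It does not divide $\Delta_h$ if $d=\deg h\ge3$. Otherwise the $d$-th power sum in $n$ variables would depend only on the first two elementary symmetric functions, whereas its derivative with respect to the third is $d$ times the complete symmetric function of degree $d-3$. So $\chi_n$ is again a polynomial.

Let $n=2$, and give $k_1$, $l_1$ the colour $\alpha$ and $k_2$, $l_2$ the colour $\beta$. If $\alpha\ne\beta$, then $\Delta_{ye_\alpha}=k_1-l_1$. If $\alpha=\beta$, then $\Delta_{y^2e_\alpha}=2(k_1-l_1)(k_1-l_2)$, and the skew-symmetric polynomial $\Delta_{y^2e_\alpha}\chi_2$ is divisible by $k_1-k_2$. In both cases $\chi_2$ has at most simple poles along the zeros of these linear factors, and
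\begin{gather*}
\vartheta_{\alpha\beta}(k_1,k_2):=(k_1-l_1)\chi_2\big|_{l=k}
\end{gather*}
is a polynomial. It is a skew-symmetric kernel, because $\chi_2$ is invariant under exchanging $(k_1,l_1)$ with $(k_2,l_2)$, while $k_1-l_1$ changes sign.

By Wick's theorem, $Y_\vartheta(f)$ has no symbols with $n\ge3$, and its symbol $\varphi_2$ is $\Delta_f\chi_\vartheta$, where
\begin{gather*}
\chi_\vartheta=\frac{\vartheta_{\alpha\beta}\big(\frac{k_1+l_1}2,\frac{k_2+l_2}2\big)}{k_1-l_1}-\delta_{\alpha\beta}\frac{\vartheta_{\alpha\alpha}\big(\frac{k_1+l_2}2,\frac{k_2+l_1}2\big)}{k_1-l_2}.
\end{gather*}
The difference $\chi_2-\chi_\vartheta$ has no pole along $k_1=l_1$. For $\alpha=\beta$, skew-symmetry excludes a pole along $k_1=l_2$ as well. Hence it is a polynomial, and the functional $K$ with symbols $\chi_2-\chi_\vartheta,\chi_3,\chi_4,\dots$ satisfies~\eqref{eq:decomposition}. Finally, restricting the symbols in~\eqref{eq:decomposition} to $l=k$ gives~\eqref{eq:residue}, which implies uniqueness.
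\end{proof}

\subsection{Classification}\label{subsection:classification}

A \emph{scattering phase} is an element $\theta=s\theta^{ab}f_a\otimes f_b$ of $s\big(\Lambda^2W\big)[[s]]$. Given $\theta$, we let the currents evolve in an auxiliary time $t$ by
\begin{gather}\label{eq:flow}
\frac{\p\rho_f}{\p t}=\omega_f,\qquad\frac{\p j_{f,h}}{\p t}=S(\rho_f,\omega_h)+\omega_{f,h},
\end{gather}
where
\begin{gather*}
\omega_f:=s\theta^{ab}j_{a,f}\circ\rho_b,\qquad\omega_{f,h}:=s\theta^{ab}j_{a,f}\circ j_{b,h}.
\end{gather*}
The right-hand sides are divisible by $s$. So, starting from free currents at $t=0$, the system has a unique solution in $\cV[t][[s]]$, and the solution is linear in $f$ and in $h$. Starting from $Z=y$, define
\begin{gather*}
H^\theta(f):=\int\rho_f\big|_{t=1}.
\end{gather*}

Next we make sense of the Bethe equations. Given $m$, $\lambda$ and $Z$, define the \emph{Bethe roots} by $Z_\alpha(y_i^\alpha)=m_\alpha+\lambda_i^\alpha-i+\frac12$, and put
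\begin{gather}\label{eq:regularized sum}
\rsum_{\alpha,i}f_\alpha(y_i^\alpha):=\sum_\alpha\sum_{j\ge0}Q_j(\lambda^\alpha)(\Phi_f)_\alpha^{(j)}(m_\alpha).
\end{gather}
This is the Euler--Maclaurin expansion of the divergent sum, with the constant of integration prescribed by~\eqref{eq:Phi Psi}. The \emph{Bethe equations} are the following equations for $Z$:
\begin{gather}\label{eq:Bethe}
Z_\alpha(y)=y-\rsum_{\beta,j}\theta_{\alpha\beta}\big(y,y_j^\beta\big),\qquad 1\le\alpha\le N.
\end{gather}
Since $\theta=O(s)$, they have a unique solution, which is found by iteration.

\begin{theorem}\label{main theorem}\quad
\begin{enumerate}\itemsep=0pt
\item[$1.$] For every scattering phase $\theta$, the functionals $H^\theta(f)$ pairwise commute. Hence they generate a quantum hierarchy $\cH^\theta$.
\item[$2.$] Each space $\cF_{m,n}[[s]]$ has a basis of common eigenvectors of the form $|\lambda\rangle+O(s)$. The eigenvalue of $H^\theta(f)$ is the sum~\eqref{eq:regularized sum}, evaluated at the solution of the Bethe equations~\eqref{eq:Bethe}.
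\item[$3.$] Every quantum hierarchy is equivalent to $\cH^\theta$ for exactly one scattering phase $\theta$.
\item[$4.$] Let $N=1$ and $H=\int u^3/6+O(s)\in\fg[[s]]$. Suppose that $H$ commutes with an element of $\fg[[s]]$ outside the $\C[[s]]$-span of $1$, $\int u$, $\int u^2$ and $H$. Then the centralizer of $H$ is a quantum hierarchy.
\item[$5.$] A quantum hierarchy preserved by $\p_\one$ is equivalent to $\cH^\DR(r)$ for exactly one $r\in s\fr[[s]]$. The Miura transformation can be chosen to commute with $\p_\one$.
\end{enumerate}
\end{theorem}

\begin{proof}
1. We show that the flow~\eqref{eq:flow} preserves~\eqref{eq:continuity}, for any initial $Z$. Commutativity then follows by integrating the first identity. The second identity is preserved because $S$ is symmetric and $\omega_{f,h}=-\omega_{h,f}$.

Suppose that the first identity holds modulo $s^k$. Modulo $s^k$ the derivations $\p_h$ then commute, so $\p_cj_{f,h}-\p_hj_{f,c}$ is killed by $\p$ and is a constant. Its integral is a sum of commutators, which vanish on the one-dimensional space $\cF_{m,0}$. Therefore
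\begin{gather}\label{eq:closed}
\p_cj_{f,h}=\p_hj_{f,c},\qquad c,f,h\in W,
\end{gather}
modulo $s^k$. Using the skew-symmetry of $\theta^{ab}$, we get modulo $s^{k+1}$
\begin{gather*}
\p_h\omega_f-\p_f\omega_h=s\theta^{ab}\big(j_{a,f}\circ\p j_{b,h}-j_{a,h}\circ\p j_{b,f}\big)=\p\omega_{f,h}.
\end{gather*}
By~\eqref{eq:S},
\begin{align*}
\frac{\p}{\p t}\big(\p_h\rho_f-\p j_{f,h}\big)&=(\omega_h)_{(0)}\rho_f+\p_h\omega_f-\p S(\rho_f,\omega_h)-\p\omega_{f,h}\\
&=\p_h\omega_f-\p_f\omega_h-\p\omega_{f,h},
\end{align*}
which vanishes modulo $s^{k+1}$. By induction, \eqref{eq:continuity} and~\eqref{eq:closed} hold exactly.

\medskip
2. We work modulo a fixed power of $s$, so that only finitely many $f_a$ occur in $\theta$. For these $a$ introduce polynomial variables $\tau^a$, and start the flow from the free currents twisted by
\begin{gather*}
Z=y-s\tau^af_a .
\end{gather*}
The operators $H(f)=\int\rho_f$ now depend on $t$ and $\tau$. They commute, and modulo $s$ they have simple joint spectrum on $\cF_{m,n}$. Since $s$ is nilpotent, the projector onto $|\lambda\rangle$ lifts to a projector $\Pi$ of rank one commuting with all $H(f)$. Put $\langle A\rangle=\tr(\Pi A)$, and let $E_f(t,\tau)=\langle H(f)\rangle$ be the eigenvalue. Then $\langle[H(f),A]\rangle=0$, and a first derivative of $E_f$ is the mean value of the corresponding derivative of $H(f)$. We will prove that
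\begin{gather}\label{eq:two derivatives}
\frac{\p E_f}{\p t}=s\theta^{ab}\Big\langle\int j_{a,f}\Big\rangle E_b,\qquad\frac{\p E_f}{\p\tau^a}=s\Big\langle\int j_{a,f}\Big\rangle .
\end{gather}

By~\eqref{eq:continuity}, for every $q\in\Z$ we have
\begin{gather*}
\big[H(f),(\rho_a)_q(\rho_b)_{-q}\big]=-q\big((j_{a,f})_q(\rho_b)_{-q}-(\rho_a)_q(j_{b,f})_{-q}\big).
\end{gather*}
Consequently only the zero modes contribute to the mean value
\begin{gather*}
\big\langle j_{a,f}(x+z)\rho_b(x)-\rho_a(x+z)j_{b,f}(x)\big\rangle=\Big\langle\int j_{a,f}\Big\rangle E_b-E_a\Big\langle\int j_{b,f}\Big\rangle .
\end{gather*}
Take the coefficient of $z^0$ by means of~\eqref{eq:OPE} and contract with $s\theta^{ab}/2$. The left-hand side becomes $\big\langle\int\omega_f\big\rangle$, and we obtain the first formula in~\eqref{eq:two derivatives}.

For the second formula we show that the twist is a conjugation, once explicit dependence on $x$ is allowed. Consider the vertex algebra $\cV[x]$, the tensor product of $\cV$ with the commutative vertex algebra $\C[x]$, where $\p x=1$. For $A,B\in\cV$,
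\begin{gather}\label{eq:x}
A_{(k)}(xB)=xA_{(k)}B,\qquad(xA)_{(k)}B=xA_{(k)}B+A_{(k+1)}B,\qquad\p(xA)=x\p A+A.
\end{gather}
Elements $\xi$ and $w_f$ of $\cV[x]$, the latter linear in $f$, define a variation $G$ of the currents:
\begin{gather*}
G\rho_f=\xi_{(0)}\rho_f+\p w_f,\qquad Gj_{f,h}=\xi_{(0)}j_{f,h}+\p_hw_f .
\end{gather*}
Let them evolve by
\begin{gather}\label{eq:gauge flow}
\frac{\p\xi}{\p t}=-\zeta,\qquad\frac{\p w_f}{\p t}=S(\rho_f,\zeta)-\zeta_f,\qquad\zeta:=s\theta^{ab}w_a\circ\rho_b,\qquad\zeta_f:=s\theta^{ab}w_a\circ j_{b,f}.
\end{gather}
We claim that $G$ then solves the linearization of~\eqref{eq:flow}. By~\eqref{eq:continuity} and~\eqref{eq:closed}, the induced variations of $\omega_f$ and $\omega_{f,h}$ are
\begin{gather*}
G\omega_f=\xi_{(0)}\omega_f+\p_f\zeta-\p\zeta_f,\qquad G\omega_{f,h}=\xi_{(0)}\omega_{f,h}+\p_f\zeta_h-\p_h\zeta_f .
\end{gather*}
The first linearized equation follows from~\eqref{eq:S}:
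\begin{gather*}
\frac{\p}{\p t}G\rho_f=-\zeta_{(0)}\rho_f+\xi_{(0)}\omega_f+\p S(\rho_f,\zeta)-\p\zeta_f=G\omega_f .
\end{gather*}
For the second one, \eqref{eq:S} gives $\p_hS(\rho_f,\zeta)=\zeta_{(0)}j_{f,h}+S(\rho_f,\p_h\zeta)$, so that
\begin{gather*}
\frac{\p}{\p t}Gj_{f,h}=\xi_{(0)}\frac{\p j_{f,h}}{\p t}+(\omega_h)_{(0)}w_f+S(\rho_f,\p_h\zeta)-\p_h\zeta_f .
\end{gather*}
On the other hand,
\begin{gather*}
G\big(S(\rho_f,\omega_h)+\omega_{f,h}\big)=\xi_{(0)}\frac{\p j_{f,h}}{\p t}+S(\p w_f,\omega_h)+S(\rho_f,\p_h\zeta-\p\zeta_h)+\p_f\zeta_h-\p_h\zeta_f .
\end{gather*}
The two expressions agree, since $S(\p w_f,\omega_h)=(\omega_h)_{(0)}w_f$ and $S(\rho_f,\p\zeta_h)=\p_f\zeta_h$. This proves the claim.

Now fix $a$, and put $c=sf_a$ and $\delta=\p/\p\tau^a$. Consider data of the form
\begin{gather}\label{eq:ansatz}
\xi=x\rho_c+\xi^0,\qquad w_f=-xj_{f,c}+w_f^0,
\end{gather}
where $\xi^0$ and $w^0_f$ do not contain $x$. This form is preserved in time. Indeed, by~\eqref{eq:x} the system~\eqref{eq:gauge flow} preserves $\cV\oplus x\cV$, and the coefficients of $x$ satisfy~\eqref{eq:gauge flow} on their own. The pair $(\rho_c,-j_{f,c})$ is a solution by~\eqref{eq:flow}, with $\zeta=-\omega_c$ and $\zeta_f=-\omega_{c,f}$. For the data~\eqref{eq:ansatz}, the terms of $G$ containing $x$ cancel by~\eqref{eq:continuity} and~\eqref{eq:closed}:
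\begin{gather}\label{eq:G}
G\rho_f=(\rho_c)_{(1)}\rho_f-j_{f,c}+\xi^0_{(0)}\rho_f+\p w_f^0,\qquad Gj_{f,h}=(\rho_c)_{(1)}j_{f,h}+\xi^0_{(0)}j_{f,h}+\p_hw^0_f .
\end{gather}

Let us arrange that $G=\delta$ at $t=0$. We have $\delta Z=-c$ and $\delta X=\widetilde cX'$, so~\eqref{eq:Phi Psi} gives
\begin{gather*}
\delta\Phi_f=\Psi_{c,f},\qquad\delta\Psi_{f,h}=\widetilde c\,\widetilde f\,\widetilde h' .
\end{gather*}
By the first of these formulas and~\eqref{eq:continuity}, the field $\delta\rho_f-(\rho_c)_{(1)}\rho_f+j_{f,c}$ has zero integral. Write it as $\p w_f^0$ and take $\xi^0=0$. Then $G\rho_f=\delta\rho_f$. Both variations satisfy the linearization of $\p_h\rho_f=\p j_{f,h}$, so $Gj_{f,h}-\delta j_{f,h}$ is a constant. By the second formula and Lemma~\ref{lemma:bilinear}, its integral is the commutator $\big[H(h),\int w^0_f\big]$. Hence the constant is zero.

Thus $G$ and $\delta$ solve the linearization of~\eqref{eq:flow} with the same initial data, and they coincide for all $t$. Integrating the first formula in~\eqref{eq:G} and using~\eqref{eq:continuity}, we find
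\begin{gather*}
\delta H(f)=\int j_{c,f}+\Big[\int\xi^0,H(f)\Big].
\end{gather*}
Taking mean values gives the second formula in~\eqref{eq:two derivatives}.

The two formulas combine into a closed system of Burgers type,
\begin{gather*}
\frac{\p E_f}{\p t}=\theta^{ab}E_b\frac{\p E_f}{\p\tau^a}.
\end{gather*}
Along the line $\tau^a(t)=\tau^a-t\theta^{ab}E_b(0,\tau)$, the differences $E_f(t,\tau(t))-E_f(0,\tau)$ satisfy a homogeneous linear system of ODEs and vanish at $t=0$. So they vanish identically. Therefore $E_f(1,0)=E_f(0,\tau)$, where $\tau$ solves $\tau^a=\theta^{ab}E_b(0,\tau)$. Such a $\tau$ is found by iteration, because $E_b(0,\tau)$ depends on $\tau$ only through $s\tau$. By~\eqref{eq:Hopf}, $E_f(0,\tau)$ is the sum~\eqref{eq:regularized sum}, and the equation for $\tau$ implies that $Z=y-s\tau^af_a$ solves~\eqref{eq:Bethe}.

\medskip
3. It is immediate from~\eqref{eq:flow} that
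\begin{gather}\label{eq:variation of theta}
H^{\theta+s^k\vartheta}(f)=H^\theta(f)+s^kY_\vartheta(f)+O\big(s^{k+1}\big),\qquad k\ge1.
\end{gather}
Let $U$ be as in Lemma~\ref{lemma:cocycles}, and let $H(f)=I_f+O(s)$, $f\in U$, be a commuting linear family. Suppose that, after a Miura transformation,
\begin{gather*}
H(f)=A(f)+s^kY(f)+O\big(s^{k+1}\big)
\end{gather*}
for some linear map $A\colon U\to\cH^\theta$. This holds for $k=1$ and $\theta=0$. Both $H$ and $A$ are commuting families, so $Y$ satisfies the hypothesis of the lemma and has a decomposition~\eqref{eq:decomposition}. Replacing $\theta$ by $\theta+s^k\vartheta$ removes the term $Y_\vartheta$. Applying ${\rm e}^{s^k\ad K}$ to $H$ removes the commutator. The remainder in $\fh$ is absorbed into $A$. This increases $k$, and the process converges $s$-adically. So a Miura transformation maps $H(U)$ into some $\cH^\theta$. For $U=W$ the image generates $\cH^\theta$, because it does so modulo $s$.

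For uniqueness we prove the following statement:
\begin{gather}\label{eq:rigidity}
\text{if $H$ and $H'=H+s^kY+O\big(s^{k+1}\big)$ generate equivalent hierarchies, then $\res Y=0$.}
\end{gather}
Let ${\rm e}^{\ad K}\cH=\cH'$ with $K=s^iK_i+O\big(s^{i+1}\big)$, and consider ${\rm e}^{\ad K}H(f)-H'(f)\in\cH'$. If $i<k$, its coefficient of $s^i$ shows that $[K_i,I_f]\in\fh$, so $K_i\in\fh$ by~\eqref{eq:normalizer}. Lift $K_i$ to $\widehat K\in\cH$. The transformation ${\rm e}^{-s^i\ad\widehat K}$ acts trivially on $\cH$, and composing with it increases $i$. We may therefore take $i=k$. Then $Y(f)-[K_k,I_f]\in\fh$, which proves~\eqref{eq:rigidity}. By~\eqref{eq:variation of theta}, distinct phases give inequivalent hierarchies.

\medskip
4. The functionals $1$, $\int u$ and $\int u^2$ are central in $\fg$. Let $H'$ be the additional element commuting with $H$. Subtracting a combination of $1$, $\int u$, $\int u^2$, $H$ and dividing by a power of $s$, we may assume that $H'|_{s=0}$ is not in the span of $1$, $\int u$, $\int u^2$, $\int u^3$. By~\eqref{eq:normalizer}, it equals $I_h+\mathrm{const}$ with $\deg h\ge3$. After adding central terms to $H$ and $H'$, the argument of part~3 with $U=\mathrm{span}\big(y^2,h\big)$ places $H$ in a quantum hierarchy $\cH$. The lowest coefficient of any element commuting with $H$ lies in $\fh$, again by~\eqref{eq:normalizer}. Subtracting elements of $\cH$ order by order, we see that the centralizer of $H$ is $\cH$.

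\medskip
5. Define $T\colon W\to W$ by $(Tf)_\alpha=\nu_\alpha f_\alpha'$, and extend $T$ to $\Lambda^2W$ as a derivation. The operator $\p_\one$ is a derivation of all products in $\cV$. Shifting $u^\alpha$ by an integer shifts the sites of colour $\alpha$. Hence $\p_\one I(\Phi)=I(T\Phi)$, and for $Z=y$ the free currents satisfy
\begin{gather*}
\p_\one\rho_f=\rho_{Tf}+\mathrm{const},\qquad\p_\one j_{f,h}=j_{Tf,h}+j_{f,Th}+\mathrm{const}.
\end{gather*}
For $Y$ as in~\eqref{eq:decomposition} it follows that
\begin{gather}\label{eq:equivariance}
\p_\one Y(f)-Y(Tf)\equiv Y_{T\vartheta}(f)+[I_f,\p_\one K]\pmod\fh .
\end{gather}

Suppose that $H$ and $H'=H+s^kY+O\big(s^{k+1}\big)$ both generate hierarchies preserved by $\p_\one$. Write $\p_\one H(f)=H(T_sf)+b(f)$, where $T_s=T+O(s)$ and $b(f)\in\C[[s]]$. The element $\p_\one H'(f)-H'(T_sf)-b(f)$ of $\cH'$ is divisible by $s^k$, and its coefficient of $s^k$ is the left-hand side of~\eqref{eq:equivariance}. So this coefficient lies in $\fh$. Lemma~\ref{lemma:cocycles} and~\eqref{eq:normalizer} now give
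\begin{gather}\label{eq:invariance}
T\vartheta=0,\qquad\p_\one K\in\fh .
\end{gather}

Replacing $r$ by $r+s^k\dot r$, with $\dot r\in\fr$, changes the DR Hamiltonians by $s^kY^{\dot r}+O\big(s^{k+1}\big)$, where $Y^{\dot r}$ is linear in $\dot r$ and independent of $r$. By~\eqref{eq:invariance} we obtain a linear map
\begin{gather*}
L\colon\ \fr\to\ker\big(T|_{\Lambda^2W}\big),\qquad\dot r\mapsto\res Y^{\dot r}.
\end{gather*}
We claim that $L$ is bijective. The elements of degree $\ell$ in the target are the kernels
\begin{gather*}
C_{\alpha\beta}(y/\nu_\alpha-y'/\nu_\beta)^\ell,\qquad C^T=(-1)^{\ell+1}C,
\end{gather*}
and the coefficient $\dot r_\ell$ is subject to the same condition as $C$. Denote by $\dot G$ the variation of $\oG_{\one,1}$. At $s=0$ this Hamiltonian is $I_f$ with $f_\alpha=y^2/(2\nu_\alpha)$. If $\deg\dot r\le\ell$, then $\dot G$ has weight at most $\ell+3$ by~\eqref{eq:dimension}. So its symbol $\varphi_2$ has degree at most $\ell+1$, and $\deg L(\dot r)\le\ell$ by~\eqref{eq:residue}. Comparing dimensions, we only have to show that $L$ is injective.

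First let $\dot r=z^{2g-1}E_{\alpha\alpha}$, where $E_{\alpha\alpha}$ is a matrix unit. By Mumford's formula~\cite{Mum83}, the variation of the CohFT is a nonzero multiple of $\mathrm{ch}_{2g-1}(\mathbb E)$ in the colour $\alpha$. This class vanishes in genus less than $g$, and in genus $g$ it is a nonzero multiple of $c_g(\mathbb E)c_{g-1}(\mathbb E)$. The coefficients of the ILW Hamiltonian~\cite{Bur15} are the integrals
\begin{gather*}
\int_{\oM_{g,3}}\DR_g(0,n,-n)\,\psi_1c_g(\mathbb E)c_{g-1}(\mathbb E)=\frac{|B_{2g}|}{(2g)!}n^{2g}.
\end{gather*}
In view of~\eqref{eq:dimension}, $\dot G$ is therefore a constant plus a nonzero multiple of $\sum_{n\ge1}n^{2g}p^\alpha_{-n}p^\alpha_n$. The symbol $\varphi_2$ of this sum is $(k_1-l_1)^{2g}-(k_1-l_2)^{2g}$. By~\eqref{eq:residue}, $L(\dot r)$ is a nonzero multiple of $(y-y')^{2g-1}E_{\alpha\alpha}$. So $L$ is injective on diagonal matrices.

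Now let $\dot r$ be nondiagonal. Choose $\alpha\ne\beta$ with $(\dot r_\ell)_{\alpha\beta}\ne0$ and $\ell$ as large as possible. The value of $\dot G$ on $\cF_{m,0}$ is a polynomial in $m$, to which the diagonal part of $\dot r$ contributes only a constant. By~\eqref{eq:dimension}, the monomial $m_\alpha^{\ell+2}m_\beta$ can come only from genus zero. By the dilaton equation, its coefficient is
\begin{gather*}
\frac{\ell+1}{(\ell+2)!}\int_{\oM_{0,\ell+3}}\dot c_{0,\ell+3}(e_\alpha,\dots,e_\alpha,e_\beta)=-\frac{\ell+1}{(\ell+2)!}\,\nu_\alpha^{-\ell-1}(\dot r_\ell)_{\alpha\beta}\ne0,
\end{gather*}
where $\dot c$ is the variation of the CohFT. For $\ell=0$ the equality follows directly from the formula for the topological field theory. For $\ell\ge1$, each vertex in Givental's formula has a single colour, and each vertex of a stable tree with one edge has at least two legs. So only the term $-\dot r_\ell\psi^\ell$ at the last leg contributes, as stated. If $L(\dot r)$ were zero, $\dot G$ would be a commutator plus an element of $\fh$. By~\eqref{eq:Hopf}, its value on $\cF_{m,0}$ would then contain no mixed monomials. This proves that $L$ is bijective.

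Let $\cH$ be preserved by $\p_\one$, and suppose that its generators differ from those of $\cH^\DR(r)$ by $s^kY+O\big(s^{k+1}\big)$. By~\eqref{eq:invariance}, $\res Y=L(\dot r)$ for some $\dot r$. After replacing $r$ by $r+s^k\dot r$, we have $Y(f)\equiv[I_f,K]$ modulo $\fh$, with $\p_\one K\in\fh$. Since $\p_\one$ maps $\fh$ onto $\fh$, we can choose $K$ with $\p_\one K=0$. Applying ${\rm e}^{s^k\ad K}$ to $\cH$ and changing its generators, we increase $k$ and keep the invariance under $\p_\one$. The limit gives the required equivalence. Uniqueness of $r$ follows from~\eqref{eq:rigidity} and the injectivity of $L$.
\end{proof}

\subsection{Consequences}\label{subsection:consequences}

For one field, parts~4 and~5 together give the quantum form of Hodge universality.

\begin{corollary}
Let $N=1$ and $\one=e_1$. Suppose that
\begin{gather*}
H=\int\left(\frac{u^3}6+sP(u_x,u_{xx},\dots;s)\right)\in\fg[[s]]
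\end{gather*}
has one additional conservation law, in the sense of part~$4$ of the theorem. Then a quantum Miura transformation takes $H$, up to multiples of $1$ and $\int u$, to the Hamiltonian $\oG_{\one,1}$ of a unique Hodge CohFT $\exp\big(\sum_gt_g\,\mathrm{ch}_{2g-1}(\mathbb E)\big)$, where $t_g\in s\C[[s]]$ and $t_g\to0$ $s$-adically.
\end{corollary}
\begin{proof}
Since $\p_\one H=\int u^2/2$ is central, $\p_\one$ preserves the centralizer of $H$. By parts~4 and~5, a Miura transformation commuting with $\p_\one$ takes this centralizer to $\cH^\DR(r)$ for a unique $r$. After the transformation, $\p_\one\big(H-\oG_{\one,1}\big)$ is a constant, so the string equation shows that $H-\oG_{\one,1}$ is a combination of $1$ and $\int u$. By Mumford's formula, the CohFTs $c^r$ of rank one are those in the statement.
\end{proof}

The other two consequences use the weight. Give $s$ weight $-1$ and $y$, $y'$ weight $1$. For $Z=y$ and monomials $f$, $h$, formula~\eqref{eq:bosonization} shows that the free currents $\rho_f$ and $j_{f,h}$ have weights $\deg f+1$ and $\deg f+\deg h$. It also shows that each of their monomials contains an even number of derivatives. The operations $\circ$ and $S$ preserve this parity, because the contraction of two fields $u^\alpha$ is an even function. So, if $\theta$ has weight $0$, then $H^\theta(f)$ has weight $\deg f+1$ and contains only even numbers of derivatives.

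\begin{corollary}
Let $P_{\alpha,d}(u)=(u^\alpha)^d+O\big(u^{d+1}\big)$, $1\le\alpha\le N$, $d\ge1$, be formal power series whose integrals commute for the Poisson bracket of the operator $\delta^{\alpha\beta}\p_x$. Then there are local functionals $\int\big(P_{\alpha,d}+O(\hbar)\big)$, formal power series in $u$ and $\hbar$, that commute for the quantization $\big[p^\alpha_a,p^\beta_b\big]={\rm i}\hbar a\delta^{\alpha\beta}\delta_{a+b,0}$.
\end{corollary}
\begin{proof}
For a field or functional of weight $w$, let $\cl$ denote its part of degree $w$ in $u$. This part contains no derivatives, and $\cl(A\circ B)=\cl(A)\cl(B)$. Let $\theta$ have weight $0$, and let $H\in\cH^\theta$ have weight $d$. A monomial with $n$ factors in a coefficient of weight $w$ enters $s^dH(u/s)$ with the power $s^{w-n}$. This exponent is nonnegative and has the parity of the number of derivatives, so it is even. Thus $s^dH(u/s)$ is a series in $s^2={\rm i}\hbar$ with constant term $\cl(H)|_{s=1}$. In particular, the elements of $\cl\big(\cH^\theta\big)$ Poisson commute. It remains to choose $\theta$ so that they include all $s^{-d}P_{\alpha,d}(su)$.

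Suppose that this has been achieved modulo $s^k$, and let $Y(f)\in\C[u]$ be the discrepancy at order $s^k$ for the Hamiltonian with leading term $\cl(I_f)$. Densities without derivatives Poisson commute exactly when their Hessians commute. So, for $\alpha\ne\beta$,
\begin{gather*}
\frac{\p^2Y(f)}{\p u^\alpha\p u^\beta}=\big(f'_\alpha(u^\alpha)-f'_\beta\big(u^\beta\big)\big)\vartheta_{\alpha\beta},\qquad\vartheta_{\alpha\beta}:=\frac{\p^2Y(ye_\alpha)}{\p u^\alpha\p u^\beta}=-\vartheta_{\beta\alpha}.
\end{gather*}
The same identity for the pair $\beta,\gamma$ and $f=ye_\alpha$ shows that $\vartheta_{\alpha\beta}$ does not depend on $u^\gamma$ when $\gamma\ne\alpha,\beta$. Setting $\vartheta_{\alpha\alpha}=0$, we get an element $\vartheta\in\Lambda^2W$ of degree $k$. The polynomial
\begin{gather*}
\cl(Y_\vartheta(f))=\vartheta^{ab}\sum_{\alpha,\beta}(\Psi_{a,f})_\alpha(u^\alpha)\,(\Phi_b)_\beta\big(u^\beta\big)
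\end{gather*}
has the same mixed derivatives as $Y(f)$. The difference is a sum of polynomials in one variable, so it lies in $\cl(\fh)$. Replacing $\theta$ by $\theta+s^k\vartheta$ and changing generators completes the induction step.
\end{proof}

The next statement was conjectured in~\cite{IR22}, following a suggestion of Zagier, and proved to first order in~\cite{IR24}.

\begin{corollary}
Let $\oG_d$ be the quantum KdV Hamiltonians, normalized by $\sigma=-1$. Their eigenvalues belong to $\mathbb Q[m,Q_2,Q_3,\dots][[s]]$ and are homogeneous of weight $d+2$, where $m$, $Q_j$ and $s$ have weights $1$, $j$ and $-1$.
\end{corollary}
\begin{proof}
We first check that $\oG_d$ has weight $d+2$. By~\eqref{eq:ILW}, $\oG_1$ is homogeneous up to a constant, so it commutes with each homogeneous component of $\oG_d$. By~\cite[Theorems~1.2 and~1.3]{IR22}, the normalized graded trace over $\cF_m$ of a functional of weight $w$ is a polynomial in $m$ with quasimodular coefficients of total weight $w$, and the trace of $\oG_d$ has weight $d+2$. (The operator $\mathcal B$ of~\cite{IR22} sends a monomial to the corresponding iterated $(-1)$-product.) Hence a component of any other weight vanishes on $\cF_{m,0}$ for all $m$. Its lowest coefficient lies in $\fh$, so the component is zero by~\eqref{eq:Hopf}.

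In each step of the proof of part~3 we can now keep only the homogeneous components of the appropriate weight, and all choices can be made over $\mathbb Q$. Thus $\oG_d$ is conjugate to $H^\theta(f)$, with $\theta$ of weight $0$ and $f\in W[[s]]$ of weight $d+1$. Formulas~\eqref{eq:regularized sum} and~\eqref{eq:Bethe} are then homogeneous and, at each order in $s$, polynomial in $m$ and the $Q_j$.
\end{proof}

The proof of part~3 also computes the phase of a given hierarchy, order by order. For the ILW Hamiltonian~\eqref{eq:ILW}, with $\kappa=s(\sigma+\mu)/12$, one finds
\begin{gather*}
\theta=-\kappa(y-y')-\frac{\kappa^2}4\big(y^2-y'^2\big)+O\big(s^3\big),\qquad f=\frac{y^2}2+\frac{\kappa y^3}3+\frac{5\kappa^2y^4}{16}+O\big(s^3\big).
\end{gather*}
The Bethe equations give the eigenvalues
\begin{gather*}
\frac{m^3}6+mQ_2+Q_3+\kappa\big(2Q_4+Q_2^2\big)+\frac{3\kappa^2}2(5Q_5+Q_2Q_3)+O\big(s^3\big).
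\end{gather*}
For $m=0$ and the two partitions of $2$, they exceed the vacuum eigenvalue by $5\kappa\pm\big(1+\frac92\kappa^2\big)+O\big(s^3\big)$. This agrees with the values $5\kappa\pm\sqrt{1+9\kappa^2}+O\big(s^3\big)$ obtained by diagonalizing~\eqref{eq:ILW} directly on $\cF_{0,2}$.

\end{document}
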